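\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[prop]{Definition}
\newtheorem{notation}[prop]{Notation}
\newtheorem{remarks}[prop]{Remarks}

\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\sm}{\smallsetminus}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\numberwithin{equation}{section}

\begin{document}
\title{Almost regular $2$-elements in periodic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge5$ we construct an infinite, finitely generated, simple
periodic group with a self-centralizing element of order $2^n$.
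Thus Shunkov's theorem on almost regular involutions does not extend
to $2$-elements.
\end{abstract}

\maketitle

\section{Introduction}

An element or an automorphism of a group $G$ is {\it almost regular}
when its centralizer in $G$ is finite. The group $G$ is {\it periodic}
when all its elements have finite order, and {\it locally finite} when
all its finitely generated subgroups are finite.

Shunkov \cite{Sh} proved that a periodic group with an almost regular
involution is locally finite. For elements of odd prime order this is
false, by the examples of Deryabina and Ol'shanskii \cite{DO}. There
remains the question whether a periodic group with an almost regular
element of order $2^n$ has to be locally finite. Rocco and Shumyatsky
\cite{RS} gave a positive answer for residually finite groups, and for
such groups Shalev \cite{Sha} treated all finite $2$-subgroups with
finite centralizer; see \cite{Shu} for a survey. Free Burnside groups
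of large even exponent give no counterexample, since their finite
$2$-subgroups have infinite centralizers \cite{IO}. We show that the
answer is negative.

\begin{thm}\label{thm main}
For every $n\ge5$ there is an infinite, simple, periodic, $2$-generator
group $G$ with an element $a$ of order $2^n$ such that
\begin{enumerate}
\item $C_G(a)=\lan a\ran$;
\item the involutions of $G$ are conjugate, and their centralizers are
solvable of derived length at most $n$ and of exponent dividing
$2^n3^{n-1}$.
\end{enumerate}
\end{thm}

\begin{cor}
If $m$ does not divide $16$, then some periodic group that is not
locally finite has an almost regular automorphism of order $m$.
\end{cor}
\begin{proof}
Write $m=kl$, where $k$ is an odd prime or $k=32$. By \cite{DO} or by
Theorem \ref{thm main}, there is an example $G$ with an automorphism
$\phi$ of order $k$. Take the automorphism
$(g_1,\dots,g_l)\mapsto(g_2,\dots,g_l,\phi(g_1))$ of $G^l$.
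\end{proof}

Here is the plan of the proof. Let $\nu$ be the involution in
$\lan a\ran$. Following Gromov \cite{Gr} and Ol'shanskii \cite{Ol}, we
obtain $G$ as a limit of hyperbolic groups, giving the elements finite
order one at a time. At each stage $K=C(\nu)$ is a finite solvable
group in which $a$ is self-centralizing. The difficulty comes from the
products $\nu\nu^g$. If such a product has odd order, then $gs\in C(\nu)$
for a power $s$ of it (cf.\ \cite[Lemma 3.4]{Se}). So $K$ has to grow,
and to keep $K$ solvable we have to impose relations in which the new
element occurs only four times.

In Proposition \ref{prop mid} we adjoin an involution that interchanges
$\nu$ and $\nu^g$, in the spirit of \cite{RST}, and we impose these
short relations. We control the quotient with a weight test, as in
\cite{Ge} and \cite{MW}. The test needs two conditions on products of
few elements from conjugates of $K$, called (A3) and (A4) below. Most
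of the work is to show that they survive. In Proposition
\ref{prop fill} we show that they also survive when we factor out a
high power of an element. The theorem follows by iteration.

We remark that the orders $4$, $8$ and $16$ are not settled here. The
assumption $n\ge5$ is used in Lemma \ref{lem circuits}.

\section{Notation and preliminary results}

\begin{notation}
\begin{enumerate}
\item
The integer $n\ge5$ is fixed. A {\it marked group} is a group $H$ with
an epimorphism $\chi\colon H\to\ZZ/2^n$. Put $H^{[0]}=H$. For
$0\le j\le n-2$, call a homomorphism $\phi\colon H^{[j]}\to S_3$
{\it signed} if $\phi(x)$ is odd exactly when $2^{j+1}\nmid\chi(x)$,
and let $H^{[j+1]}$ be the intersection of the kernels of the signed
homomorphisms.
\item
$\calk$ is the class of finite marked groups $K$ with a given element
$a$ of order $2^n$ such that $\chi(a)=1$ and $K^{[n-1]}=\lan\nu\ran$,
where $\nu=a^{2^{n-1}}$. We put $U=K^{[2]}$.
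\item
Suppose that $K\in\calk$ is a subgroup of $G$ and $C_G(\nu)=K$. The
conjugates of $\nu$ are called {\it points}. We write $g\cdot p=gpg^{-1}$.
For $p=g\cdot\nu$ put $K_p=gKg^{-1}$ and $U_p=gUg^{-1}$. For an
involution $x$ that is not a point put $K_x=U_x=\lan x\ran$.
\item
A {\it bend} of an element of the free product $U_x*U_y$ is a syllable
of its normal form that is not an involution.
\end{enumerate}
\end{notation}

\begin{remarks}\label{rem K}
\begin{enumerate}
\item
By induction, $\chi(H^{[j]})$ is generated by $2^j$, and a homomorphism
that preserves $\chi$ respects the series. So $H^{[j]}$ is normal in
$H$. It has finite index if $H$ is finitely generated.
\item
Let $K\in\calk$ and $O=\ker\chi$. Then $a^{2^j}\in K^{[j]}$, and
$(O\cap K^{[j]})/(O\cap K^{[j+1]})$ is an elementary abelian $3$-group
inverted by $a^{2^j}$. Hence $K=O\rtimes\lan a\ran$ has derived length
at most $n$ and exponent dividing $2^n3^{n-1}$, and $\nu$ is its only
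involution. Also $a$ generates its own centralizer in $K$ and in every
quotient of $K$ by a normal subgroup of odd order.
\end{enumerate}
\end{remarks}

\begin{Def}
Let $K\in\calk$ be a subgroup of $G$. The pair $(G,K)$ is
{\it admissible} if every involution of $G$ is conjugate to $\nu$ and
the following hold.
\begin{itemize}
\item[(A1)] $G$ is hyperbolic, and its elements of prime order have
finite centralizers.
\item[(A2)] $K\cap K^g=1$ for all $g\in G\sm K$. In particular
$C_G(\nu)=K$.
\item[(A3)] If $p_1,p_2,p_3$ are points, $1\ne u_i\in U_{p_i}$ and
$u_1u_2u_3=1$, then $p_1=p_2=p_3$.
\item[(A4)] If $x,y$ are involutions and $xy$ has infinite order, then
every nontrivial element of $U_x*U_y$ with at most four bends has
nontrivial image in $G$.
\end{itemize}
\end{Def}

\begin{remarks}\label{rem A}
\begin{enumerate}
\item
In a hyperbolic group, an element of infinite order lies in a unique
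maximal virtually cyclic subgroup $D$. We call such subgroups
{\it maximal elementary}. For $g\notin D$ the group $D\cap D^g$ is
finite. Under (A1), $D$ is infinite cyclic or infinite dihedral.
\item
Assume (A4) for $x,y$. Let $p_1,\dots,p_k$, with $1\le k\le4$, be points
of $\lan x,y\ran$ with $p_i\ne p_{i+1}$, and let
$v_i\in U_{p_i}\sm\lan p_i\ran$. Then $v_1\cdots v_k\notin\lan x,y\ran$.
Indeed, for $d\in\lan x,y\ran$, the word $v_1\cdots v_kd$ defines an
element of $U_x*U_y$ with exactly $k$ bends.
\item
Assume (A2) and (A3), and assume that $C_G(x)=\lan x\ran$ for each
involution $x$ that is not a point. Then (A3) holds for arbitrary
involutions $p_i$. For suppose that $u_3=p_3$ is not a point. If
$u_1^2=1$, then $u_3$ inverts $u_2$, so it centralizes $p_2$; this gives
$u_2=u_3$ and $u_1=1$. Thus $u_1^2\ne1$, and likewise $u_2^2\ne1$, so
$p_1,p_2$ are points. Now $(u_1u_2u_1^{-1})u_1^2u_2=1$ gives $p_1=p_2$.
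So $u_3\in K_{p_1}$, a contradiction.
\end{enumerate}
\end{remarks}

We next record the general results that we use.

\begin{lemma}[Smith; see {\cite[VII.10]{Br}}]\label{lem smith}
A group of prime order acting cellularly on a finite-dimensional
contractible complex has a nonempty connected fixed set.
\end{lemma}

\begin{lemma}[{\cite[Theorem 1.10]{MP}}]\label{lem MP}
A group is hyperbolic relative to an infinite subgroup $D$ if and only
if it acts cocompactly on a connected $2$-complex so that edge
stabilizers are finite, the infinite vertex stabilizers are the
conjugates of $D$, and, for some constant $C$, every integral $1$-cycle
$\zeta$ bounds an integral $2$-chain of $\ell^1$-norm at most
$C\|\zeta\|_1$.
\end{lemma}

\begin{lemma}\label{lem dehn}
Let $G$ be hyperbolic, let $P$ be a maximal elementary subgroup, and let
$\lan h\ran$ be an infinite normal subgroup of $P$. Let $N_m$ be the
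normal closure of $h^m$ in $G$, and put $G_m=G/N_m$ and
$P_m=P/\lan h^m\ran$. The following hold for all large $m$.
\begin{enumerate}
\item
$G_m$ is hyperbolic, $P_m$ embeds in $G_m$, and so does any finite
subset of $G$ given in advance \cite{Os}.
\item
$N_m$ is freely generated by the elements $gh^mg^{-1}$, where $g$ runs
over a suitable left transversal of $PN_m$ in $G$
\cite[Theorem 2.5]{Su}.
\item
The cusped space of $(G_m,P_m)$ is $\delta$-hyperbolic with $\delta$
independent of $m$. If $D$ is a given maximal elementary subgroup not
conjugate to $P$, then $D$ embeds in $G_m$, and the same holds for
$(G_m,\{P_m,D\})$ \cite{Os}, \cite[Proposition 2.2]{GM}.
\end{enumerate}
\end{lemma}

Here the cusped space is the Cayley graph, for a fixed generating set
of $G$, with a combinatorial horoball attached to each peripheral
coset. The cited results apply because $G$ is hyperbolic relative to
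$P$ and to $\{P,D\}$ \cite[Theorem 7.11]{Bo}.

\begin{lemma}\label{lem pingpong}
For each $\delta$ there is a $c$ with the following property. Let $A,B$
be finite groups of isometries of a geodesic $\delta$-hyperbolic space
such that $A*B\to\lan A,B\ran$ is not injective. Then some point is moved
at most $c$ by a nontrivial element of $A$ and by a nontrivial element
of $B$.
\end{lemma}
\begin{proof}
Choose $\xi_A,\xi_B$ whose orbits under $A$, respectively $B$, have
diameter $O(\delta)$. If the conclusion fails for a large $c$, then by
connectedness some $\xi\in[\xi_A,\xi_B]$ is moved more than $c$ by all
nontrivial $f\in A$ and $g\in B$. The Gromov products
$(f\xi|\xi_A)_\xi$ and $(g\xi|\xi_B)_\xi$ are at least $c/2-O(\delta)$,
so $(f\xi|g\xi)_\xi=O(\delta)$. By the local-to-global principle, every
nontrivial alternating word moves $\xi$.
\end{proof}

We now describe how $K$ will be enlarged.

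\begin{notation}\label{not ext}
Let $K\in\calk$.
\begin{enumerate}
\item
Let $\hat K=\lan K,z\mid[z,\nu]=1\ran$, marked by $\chi(z)=0$. Put
\[
\hat U=\hat K^{[2]},\quad R=\hat K^{[n-1]}\cap\ker\chi,\quad
K'=\hat K/R,\quad U'=\hat U/R.
\]
Since $K$ is a retract of $\hat K$, we have $K\cap\hat K^{[j]}=K^{[j]}$.
So $K\le K'\in\calk$, $U'=K'^{[2]}$ and $K\cap U'=U$.
\item
Let $\Theta$ be the Bass--Serre tree of the HNN extension $\hat K$, and
put $\Gamma_j=\hat K^{[j]}\backslash\Theta$. The group $R$ acts freely on
$\Theta$, with finite quotient $\Gamma=\Gamma_{n-1}$.
\item
A {\it corner} of $\Theta$ is a pair of distinct edges at a vertex. It
is {\it sharp} if some element of $\hat U$ fixes the vertex and maps one
edge to the other, and {\it blunt} otherwise. Sharp corners have
{\it weight} $3$ and blunt corners have weight $1$. These notions pass
to $\Gamma$. The image in $\Gamma_2$ of a reduced path backtracks exactly
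at the sharp corners. A reduced path is {\it blunt} if all its corners
are. The weight of a path or of a cycle is the sum of the weights of its
corners. A {\it circuit} is an embedded cycle.
\end{enumerate}
\end{notation}

\begin{lemma}\label{lem layer}
Let $j\le n-2$, let $\omega$ be a closed path in $\Gamma_{j+1}$, and let
$\omega'$ be its image in $\Gamma_j$.
\begin{enumerate}
\item No edge is traversed by $\omega'$ exactly once.
\item If an edge is traversed by $\omega'$ exactly twice and separates
the subgraph covered by $\omega'$, then the two corresponding edges of
$\omega$ coincide.
\end{enumerate}
\end{lemma}
\begin{proof}
We work modulo $\lan\nu\ran$. Then $\hat K^{[j]}$ is the fundamental
group of a graph of groups over $\Gamma_j$ with trivial edge groups. A
lift of $\omega$ to $\Theta$ gives an element $g\in\hat K^{[j+1]}$
represented by a loop over $\omega'$.

(1):\quad
Otherwise $\hat K^{[j]}=B*\lan g\ran$, where $B$ is the fundamental group
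of the complement of the edge. So some signed homomorphism maps $g$ to
a $3$-cycle, a contradiction.

(2):\quad
Take the base point in the given edge. Then $g=g_1g_2$ with
$g_i\in B_i$, where $B_1,B_2$ are the fundamental groups of the two parts
of the subgraph, and $B_1*B_2$ is a free factor of $\hat K^{[j]}$. A
signed homomorphism $\phi$ remains signed if we conjugate it on $B_1$
alone. As $\phi(g_1)=\phi(g_2)^{-1}$ for all signed $\phi$, we get
$\phi(g_1)\in Z(S_3)=1$. Thus $g_1\in\hat K^{[j+1]}$, which is the
assertion.
\end{proof}

\begin{lemma}\label{lem circuits}
\begin{enumerate}
\item Every circuit in $\Gamma_2$ has length at least $4$.
\item If a circuit in $\Gamma$ has length $\ell<16$, then $\ell$ is even,
its blunt subpaths have length at most $\ell/4$, and it has at least four
sharp corners. If $\ell<8$, all its corners are sharp.
\item In $\Gamma$, every circuit has weight at least $12$, and every
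nontrivial cyclically reduced cycle has weight at least $10$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1):\quad
By Lemma \ref{lem layer}(1), $\Gamma_1$ has no loops, and a circuit of
length at most $3$ in $\Gamma_2$ covers a single edge of $\Gamma_1$. So it
has length $2$, contrary to Lemma \ref{lem layer}(2).

(2):\quad
Let $S$ be the image of the circuit $\omega$ in $\Gamma_{n-2}$. Each edge
of $S$ is traversed at least twice, so $S$ has at most $7$ edges. Since
$n-2\ge3$, a circuit of $S$ maps to a closed path of length at most $7$
in $\Gamma_3$. Its image in $\Gamma_2$ has at most $3$ edges, so it is a
tree by (1). Hence $S\to\Gamma_2$ lifts to the universal cover of
$\Gamma_2$.

In this tree $\omega$ traverses each edge an even number of times. If an
edge were traversed exactly twice, its preimage would be a single
separating edge of $S$, and $\omega$ would repeat an edge by Lemma
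\ref{lem layer}(2). So $\omega$ covers at most $\ell/4$ edges of the
tree. Blunt paths embed in the tree, and (2) follows.

(3):\quad
The first claim follows from (2). A cyclically reduced cycle has a
circuit as a subpath. It has all but at most one of the corners of this
circuit, and at least one more.
\end{proof}

\section{Adjoining an involution}

In this section $(G,K)$ is admissible, and $D=\lan\nu,\nu'\ran$ is a
maximal elementary subgroup generated by two involutions.

\begin{prop}\label{prop mid}
There is a group $G'=\lan G,t\ran$ containing $G$ and $K'$, where $t$ is
an involution with $t\nu t=\nu'$, such that
\begin{enumerate}
\item $(G',K')$ satisfies {\rm(A1)--(A3)};
\item $P=\lan\nu,t\ran$ is maximal elementary, $C_{G'}(t)=\lan t\ran$, and
every involution of $G'$ is conjugate to $\nu$ or to $t$;
\item $(G',K')$ satisfies {\rm(A4)} for all pairs $x,y$ not contained in a
conjugate of $P$.
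\end{enumerate}
\end{prop}

Let $P=\lan\nu,t\ran$ be infinite dihedral, with $D\le P$ via
$\nu'=t\nu t$, and put $\hat G=G*_DP$. This group acts on a tree $T$ with
vertices $\hat G/G$ and edges $\hat G/P$, and $t$ inverts an edge. Let
$G_o$ be the stabilizer of a vertex $o$, and $D_e$ the pointwise
stabilizer of an edge $e$. A point $p$ is {\it on} $e$ if $p\in D_e$. Two
distinct edges at a vertex have at most one common point, by Remark
\ref{rem A}(1). So the fixed trees $T_p,T_q$ of distinct points have at
most one common edge.

The involutions of $G$ are conjugate in $G$, those of $D$ are conjugate
in $P$, and $C_P(\nu)=\lan\nu\ran$. Hence $C_{\hat G}(\nu)$ acts on $T_\nu$
without inversions, and transitively on vertices and on edges, with
stabilizers $K$ and $\lan\nu\ran$. We may therefore identify
$C_{\hat G}(\nu)=\hat K$ and $T_\nu=\Theta$. Define $\hat K_p$, $\hat U_p$
and $R_p$ by conjugation. Let $N$ be the normal closure of $R$, and put
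\[
G'=\hat G/N.
\]

A {\it corner} of $T$ is a corner of some $T_p$; it determines $p$. A
{\it polygon} is a cyclic sequence of edges at one vertex in which
consecutive edges form corners, and consecutive corners have distinct
points.

\begin{lemma}\label{lem local}
\begin{enumerate}
\item
A polygon has at least three corners. A triangle has at most one sharp
corner, and a quadrangle at most three. Hence the weights $w_i$ of the
corners of a polygon satisfy $\sum(5-w_i)\ge10$.
\item
If $1\ne v\in\hat K_p$ fixes a vertex $o$, then $o\in T_p$.
\item
Let $1\ne v\in\hat U_p$ fix $o$, and let $e$ be an edge at $o$ with $p$
not on $e$. Then $ve\ne e$, and $(e,ve)$ is not a sharp corner. If $v=p$,
it is not a corner.
\end{enumerate}
\end{lemma}
\begin{proof}
(1):\quad
The first claim was noted above. Let $e_0,\dots,e_k=e_0$ be a polygon
with $k\le4$ and all corners sharp, say $e_i=u_ie_{i-1}$ with
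$u_i\in\hat U_{p_i}\cap G_o$. Put $g_i=u_i\cdots u_1$ and
$v_i=g_{i-1}^{-1}u_ig_{i-1}$. The points
$g_{i-1}^{-1}\cdot p_i=g_i^{-1}\cdot p_i$ are on $e_0$, consecutive ones
are distinct, and $v_1\cdots v_k=g_k\in D_{e_0}$. This contradicts Remark
\ref{rem A}(2). If a triangle $e_0,e_1,e_2$ has sharp corners $(e_0,e_1)$
and $(e_1,e_2)$, and $r$ is the point of its third corner, then
$e_0,e_1,e_2,re_1$ is a quadrangle with four sharp corners.

(2):\quad
Otherwise $v$ fixes an edge $e\not\subset T_p$ with an end in $T_p$. Then
$v$ has finite order and lies in $D_e$. So $v$ is an involution, $v=p$,
and $e\subset T_p$.

(3):\quad
As in (2), $ve\ne e$. Suppose that $(e,ve)$ is a corner with point $r$. If
$v=p$, then $p\cdot r=r$, so $r=p$, which is false. If the corner is
sharp, then $v=ud$ with $u\in(\hat U_r\cap G_o)\sm\lan r\ran$ and
$d\in D_e$. Replacing $(u,d)$ by $(ur,rd)$ if necessary, we may assume
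that $d$ is an involution. Then (A3) gives $r=p$ again.
\end{proof}

Call an element of $\hat G$ {\it elliptic} if it fixes a vertex, and
{\it small} if it is elliptic or lies in some $\hat K_p$. A small element
that is not elliptic has an axis in $T_p$, so it determines $p$. Given a
homomorphism from the fundamental group of a surface to $\hat G$, we apply
these terms to closed curves. A simple closed curve is {\it essential} if
it is neither null-homotopic nor parallel to the boundary.

\begin{lemma}\label{lem sphere}
Let $\Sigma$ be a sphere with at least three holes, and let
$\pi_1\Sigma\to\hat G$ be a homomorphism whose image lies in no
$\hat K_p$. Assume that the boundary curves are small and not all
elliptic, and that no essential curve is small. Give a hole the value $0$
if its boundary maps into some $R_p\sm1$, otherwise the value $6$ if it
maps into some $\hat U_p\sm1$, and otherwise the value $10$. Then the sum
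of the values is at least $20$.
\end{lemma}
\begin{proof}
Choose an equivariant map from the universal cover of $\Sigma$ to $T$,
transverse to the midpoints of the edges, that sends each boundary line
to a vertex or homeomorphically onto an axis. The preimage of the
midpoints gives disjoint arcs and closed curves in $\Sigma$. The closed
curves are two-sided, hence elliptic. So each bounds a disc or is
parallel to an elliptic hole, and we can change the map to remove them.

Regard the nonelliptic holes as the vertices, and the arcs as the edges,
of a graph in the sphere. A simple closed curve that misses the arcs is
elliptic, hence neither essential nor parallel to a nonelliptic hole. So
each face is a disc containing at most one elliptic hole.

A lift of an arc joins two boundary lines, whose axes lie in $T_p$ and
$T_q$, say. Suppose $p=q$. A neighborhood of the arc and of the holes at
its ends is then a pair of pants whose group maps into $\hat K_p$. Its
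boundary curves are not essential. They are not null-homotopic either,
since there are at least three holes and an axis crosses each midpoint
at most once. So the pair of pants carries $\pi_1\Sigma$, contrary to
hypothesis. Thus consecutive corners of a face have distinct points.

Assign to each vertex $10$ minus the weight of its corners, and to each
face $10-\sum(5-w_i)$, summed over its corners. By Euler's formula these
numbers add up to $20$. A face without a hole gives a polygon, so its
number is at most $0$. It remains to compare the other numbers with the
values $0$ and $6$.

A hole in $R_p\sm1$ is a vertex of weight at least $10$, by Lemma
\ref{lem circuits}(3). A nonelliptic hole in $\hat U_p$ gives a closed
path in $\Gamma_2$. By Lemma \ref{lem circuits}(1) it has at least four
corners or two sharp ones, so its weight is at least $4$. A face
containing a hole in $\hat U_p\sm1$ has at least two corners or, by Lemma
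\ref{lem local}(3), a single blunt one. So its number is at most $6$.
\end{proof}

\begin{lemma}\label{lem embed}
Every small element of $N$ lies in some $R_p$. Hence $N\cap G=1$,
$N\cap\hat K=R$, and $N$ acts freely on $T$.
\end{lemma}
\begin{proof}
Choose a counterexample $g$ that is a product of $k$ elements of
$\bigcup R_p$, with $k$ minimal. Then $k\ge2$, and we get a sphere with
$k+1$ holes whose group maps into no $\hat K_p$. An essential curve cuts
off between $2$ and $k-1$ of the $k$ holes of value $0$. If it were small,
it would lie in some $R_p$ by minimality, and we could lower $k$. So Lemma
\ref{lem sphere} gives $10\ge20$.

The two equalities follow, because nontrivial elements of $R_p$ are not
elliptic. If $N$ contained an inversion, this would be conjugate to $t$,
and then $\nu\nu'=[\nu,t]\in N$.
\end{proof}

Thus $G$ and $K'$ embed in $G'$, and $T$ covers the graph
$Y=N\backslash T$. Corners and polygons pass to $Y$. The trees $T_p$ map
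onto subgraphs $Y_p$, indexed by $p\in G'/K'$, and we write $K'_p$, $U'_p$
for the corresponding conjugates of $K'$, $U'$. Distinct points of $G_o$
are not conjugate under $N$, so each $Y_p$ is a copy of $\Gamma$. Let $Z$
be obtained from $Y$ by attaching a cone to each $Y_p$. It is simply
connected.

A {\it cell} is a circuit in some $Y_p$; we call $p$ its point. Every
closed path in $Y$ bounds a van Kampen diagram whose faces are cells. Its
{\it area} is the sum of the lengths of its faces. A closed path inside
one $Y_p$ bounds a diagram of area at most its length. So in a diagram of
least area, faces with a common edge have distinct points, and the edges
at an interior vertex form a polygon.

We measure angles in units of $\pi/5$. If angles $\angle$ are assigned to
the corners of the faces of a diagram, the curvatures of a face $C$ and of
a vertex $o$ are
\[
10-\sum_{C}(5-\angle)\qquad\text{and}\qquad 10-5E(o)-\sum_{o}\angle,
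\]
where $E(o)$ is the Euler characteristic of the link. The total curvature
is $10$ for a disc diagram and $20$ for a sphere \cite{MW}. The
{\it standard} angle of a corner of weight $w$ is $5-w$.

\begin{proof}[Proof of Proposition \ref{prop mid}(1) and (2)]
Consider a reduced spherical diagram in $Z$, and take the stars of the
cone points as faces. Their boundaries are cyclically reduced, and faces
with a common edge have distinct points. With the standard angles all
curvatures are at most $0$, by Lemmas \ref{lem circuits}(3) and
\ref{lem local}(1). So there is no such diagram. Hence $Z$ is aspherical
\cite{Ge}, and thus contractible.

Let $g\in G'$ have prime order. Suppose first that $g\in K'_p$. If $g$
fixes a vertex $o\in Y_p$, then by (A2) for $G_o$ it preserves no other
$Y_q$ through $o$, and it fixes no edge at $o$ outside $Y_p$. Also it
inverts no edge of $Y_p$. By Lemma \ref{lem smith}, the whole fixed set of
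$g$ lies in the cone on $Y_p$. This proves (A2) for $(G',K')$, so the
indices $p$ are the points of $G'$. It also proves that
\begin{equation}\label{eq fix}
\text{a nontrivial element of $K'_p$ fixes no vertex of $Y$ outside $Y_p$.}
\end{equation}
If $g$ lies in no $K'_p$, its fixed set is discrete. So it is a single
vertex of $Y$ or the midpoint of a single edge, and $C_{G'}(g)$ is a
centralizer in a conjugate of $G$ or of $P$. Hence all centralizers of
elements of prime order are finite, $C_{G'}(t)=\lan t\ran$, and every
involution is conjugate to $\nu$ or $t$.

\step{Hyperbolicity.}
Give a diagram of least area the standard angles. Faces have curvature at
most $-2$, interior vertices at most $0$, and boundary vertices at most
$5$. So the number of faces is linear in the boundary length. Let $X$ be a
complex for $(G,D)$ as in Lemma \ref{lem MP}. Its vertices with infinite
stabilizer correspond to the edges of $Y$ at the base vertex. Take a copy
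of $X$ for each vertex of $Y$, and identify the two vertices that
correspond to the same edge of $Y$. For each cell of $Y_\nu$ choose a loop
projecting onto it, and attach a free $G'$-orbit of discs along this loop.
A $1$-cycle in the resulting complex projects to a $1$-cycle in $Y$. After
subtracting the boundaries of linearly many new discs, it is a sum of
cycles in the copies of $X$. By Lemma \ref{lem MP}, $G'$ is hyperbolic
relative to $P$. So $G'$ is hyperbolic and $P$ is maximal elementary.

\step{Condition {\rm(A3)}.}
If it fails, there is a sphere with three {\it special} holes, each
mapping into some $\hat U_p\sm R_p$, and with all other holes in
$\bigcup R_p\sm1$, whose image in $G'$ lies in no $K'_p$. Take one with the
least number of holes.

Suppose that an essential curve is small. It cuts off a disc with at
least two holes, at most one of them special. If none is special, the
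curve lies in some $R_p$ by Lemma \ref{lem embed}. If one is special, the
image of the curve in $G'$ is a nontrivial element of some $U'_q$. By (A2)
and \eqref{eq fix}, the curve then lies in some $\hat U_p\sm R_p$. In both
cases we can lower the number of holes. So no essential curve is small.

If all holes are elliptic, there are just three, and the image fixes a
vertex by Serre's lemma \cite[I.6.5]{Ser}. This contradicts Lemma
\ref{lem local}(2) and (A3) for $G$. Otherwise Lemma \ref{lem sphere} gives
$18\ge20$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop mid}(3)]
Suppose that (A4) fails for $x,y$. We may assume that $x$ is a point.
Choose a cyclically reduced nontrivial element of the kernel of
$U'_x*U'_y\to G'$ with the least number of bends. We build a diagram from
it and show that its total curvature is at most $9$.

\step{Step 1. The boundary path.}
A bar denotes the reverse of a path. If $y$ is a point, let $\gamma$ be a
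shortest path from $Y_x$ to $Y_y$. Otherwise $y$ inverts an edge $e$, and
$x$ is not on $e$ by hypothesis. In that case let $\beta$ be a shortest
path from $Y_x$ to an end of $e$, and put $\gamma=\beta\,e\,\overline{y\beta}$;
this joins $Y_x$ to $Y_{y\cdot x}$.

Follow the axis of the chosen element in the Bass--Serre tree of
$U'_x*U'_y$. We get a cyclic sequence of points $p_1,\dots,p_k$, with
$k\ge2$, elements $1\ne v_j\in U'_{p_j}$, and translates $\gamma_j$ of
$\gamma$ or $\bar\gamma$ from $Y_{p_{j-1}}$ to $Y_{p_j}$, such that
\[
\gamma_{j+1}=v_j\bar\gamma_j.
\]
Note that $p_j$ is not on the last edge of $\gamma_j$. We call the
$\gamma_j$ {\it units}. The {\it joint} between $\gamma_j$ and
$\gamma_{j+1}$ is {\it flat} if $v_j=p_j$. The other joints correspond to
the bends. Such a joint is a {\it pivot} if $v_j$ fixes the end of
$\gamma_j$, and a {\it gap} otherwise. If $|\gamma|=0$, there is a gap, since
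otherwise the relation would hold in a conjugate of $G$.

Distinct bends have distinct points. Otherwise, go from one of the two
bends to the other in the direction with fewer bends in between. The
product of the two corresponding involutions of $U'_x*U'_y$ is a
nontrivial element of the kernel with fewer bends than the chosen one.

We say that we are in the {\it exceptional case} if $y$ is not a point,
$|\beta|=1$, and some cell of length $4$ has consecutive edges
$f,\beta,e,\beta'$ with $f\subset Y_x$. Then
$\gamma'=\beta\,\overline{y\beta'}$ also joins $Y_x$ to $Y_{y\cdot x}$. Its
two edges form sharp corners with $e$ at distinct points, so by Lemma
\ref{lem local}(1) they do not form a corner. We may replace two
consecutive units $\gamma_j,\gamma_{j+1}$ by $\gamma'_j,v_j\bar\gamma'_j$,
where $\gamma'_j$ is the translate of $\gamma'$ corresponding to $\gamma_j$.
At every joint, $v_j$ still carries the incoming edge to the outgoing
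edge. In the exceptional case we do this until at most one unit is
unchanged.

\step{Step 2. The diagram.}
Close each gap by a path $\sigma_j$ in $Y_{p_j}$, and fill the resulting
closed path with a diagram. Minimize first the area plus
$\sum|\sigma_j|$, and then $\sum|\sigma_j|$. Then each $\sigma_j$ is
embedded, and no face with point $p_j$ has an edge on $\sigma_j$. Attach
to the outside of each $\sigma_j$ a {\it gap face}, with point $p_j$,
bounded by $\sigma_j$ and one new edge. Call the result $\Delta$. Its faces
are embedded, and those with a common edge have distinct points. So the
edges at each interior vertex form a polygon. By Lemma \ref{lem local}(3),
the boundary path of $\Delta$ does not backtrack.

A face is a {\it shell} if its intersection with $\partial\Delta$ is a
subpath of the boundary path of positive length. This is its
{\it outer path}, and the rest of its boundary is its {\it inner path}. Let
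$\ell$ be the length of the shell, and let $i$ and $w$ be the length and
the weight of its inner path. A shell that is a cell with $\ell=4$ and
$i=2$, and contains no cut vertex of $\Delta$, is an {\it elbow}. If a
shell is adjacent to an elbow, that is, shares an edge with it, then their
outer paths are consecutive. Let $\alpha\le2$ be the number of elbows
adjacent to a shell. The {\it charge} of the shell is $\alpha$ if it is a
cell with $\ell=4$ and $i=2$, and $5-w+\alpha$ otherwise. We will show:
\begin{itemize}
\item[($*$)] every shell has $i\ge2$, no shell has $i=\alpha=2$, and the sum
of the charges is at most $9$.
\end{itemize}

\step{Step 3. $(*)$ gives a contradiction.}
Use the standard angles at interior vertices, and the angle $0$ at cut
vertices. At any other boundary vertex, give a single corner the angle
$5$; if there are several corners, give the first and the last the angle
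$5/2$ and the others $0$. All vertices then have curvature at most $0$. A
shell has curvature at most $5-w$, and at most $5/2-w$ if it contains a cut
vertex.

Let each elbow pass one unit of curvature across each of its two inner
edges. Now each shell has at most its charge. A face that meets
$\partial\Delta$ in at most one vertex still has negative curvature, by
Lemma \ref{lem circuits}(3). Call the remaining faces {\it separating}.
The corners of a separating face on $\partial\Delta$ have
$\sum(5-\angle)\ge10$. So the face now has at most $\sum(\epsilon-w')$. This
sum is over its corners at interior vertices, $w'$ is the weight of the
corner, and $\epsilon\le2$ is the number of its edges that lie on elbows.
Move each term to the vertex of the corner.

An interior vertex now has $10$ minus a sum over its corners, in which a
corner of a separating face counts $5-\epsilon$ and any other corner counts
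$5-w'$. By Lemma \ref{lem local}(1) this sum is at least $10$, unless
some corner of a separating face lies between two elbows. Those three
corners count $7$ together, and since two are sharp there is another
corner. If there are two more, the sum is at least $11$. If there is just
one more, it also lies between the two elbows. By $(*)$ its face is not a
shell, so it is separating, and the sum is $10$. Thus the total curvature
is at most $9$, a contradiction.

\step{Step 4. Gap faces and short units.}
If a gap face is a shell, its inner path is $\sigma_j$. This maps to a
closed path in $\Gamma_2$, so it has a sharp corner or length at least $4$.
Hence $i\ge2$ and $w\ge3$, and the charge is at most $2+\alpha$.

Suppose that $|\gamma|\le1$ or that we are in the exceptional case. By Lemma
\ref{lem local}(3), two consecutive edges of $\partial\Delta$ can form a
corner only at a pivot, where it is blunt, or inside the one unchanged
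unit of the exceptional case. The two corners in that unit have distinct
points, and both involve its middle edge. So at most one outer path
contains one of them. That path has length $2$, or it has length $3$ and a
blunt corner. Every other outer path of a cell is blunt and has length at
most $5$. By Lemma \ref{lem circuits}(2), each shell that is a cell has
$i>\ell/2$, and hence $w\ge6$, apart from at most one with $\ell=4$ and
$i=2$. That one is adjacent to at most one gap face. So $(*)$ holds.

From now on $|\gamma|\ge2$, and we are not in the exceptional case.

\step{Step 5. Outer paths.}
The outer path of a cell does not cross a flat joint. It can cross a pivot
only at a blunt corner, so only if $\ell\ge8$. It cannot contain two edges
on each side of a pivot, since its point would then be fixed by $v_j$ and
so be $p_j$. Thus it consists of a {\it core}, which lies in one unit, and
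$s\le2$ further edges, each just beyond a pivot. Let $s'$ be the number of
ends of the outer path that are pivots.

If $y$ is a point, call the units {\it legs}. Otherwise the legs are the
two translates of $\beta e$ in each unit. The core lies in a leg: a cell
containing the edges on both sides of $e$ would have its point fixed by
$y$. A subpath of a leg is longer than the distance between its ends by
at most $1$. The choice of $\gamma$ also gives:
\begin{itemize}
\item[($**$)] if the outer path of an elbow ends at the $j$-th joint, then
$p_j$ is not on its inner edge at that joint.
\end{itemize}
Indeed, otherwise we could shorten $\gamma$ or $\beta$, or we would be in the
exceptional case. So gap faces that are shells have $\alpha=0$ and charge at
most $2$.

Let $C$ be a shell that is a cell. We show that its charge is at most
$2s+s'$, that $i\ge2$, and that $\alpha=0$ if $i=2$. Each bend then accounts
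for a charge of at most $2$, and $(*)$ follows. If the inner path has $c$
sharp corners, then
\begin{equation}\label{eq charge}
5-w+\alpha=6-i-2c+\alpha .
\end{equation}
Comparing the core with the rest of $\partial C$ gives
$i\ge(\ell-1)/2-s$. If $\ell\ge16$, then $i\ge8-s$. If $\ell$ is $12$ or $14$,
then $i\ge6-s>\ell/4$, so $c\ge1$. In both cases the charge is at most $s$.
If $6\le\ell\le10$ and the outer path has length $1$, then $C$ has weight at
least $14$, so $w\ge8$ and the charge is negative. So we may assume that
\begin{equation}\label{eq short}
\ell\le10,\text{ and }\ell=4\text{ if the outer path has length }1.
\end{equation}

\step{Step 6. Adjacent elbows.}
Consider the ends of the outer path that are neither at a pivot nor just
beyond one. Let $\alpha'$ be the number of elbows adjacent to $C$ at these
ends, so that $\alpha\le\alpha'+s+s'$. Extend the core by the outer paths of
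these $\alpha'$ elbows. We claim that the extended core lies in a leg.

Suppose that it crosses a flat joint, with point $p$. Let $r$ be the point
of the elbow, and let $\lambda$ and $\mu$ be its outer and inner edge at the
joint. Then $C$ contains $\mu$ and $p\lambda$. The point $r'$ of $C$ is not
$r$. It is not $p\cdot r$, since by $(**)$ and Lemma \ref{lem local}(3) the
edges $\mu$ and $p\mu$ have no common point. So the outer path of $C$ is
just $p\lambda$. Moreover $\lambda,\mu,p\lambda,p\mu$ is a quadrangle with
sharp corners at $r$ and $p\cdot r$. Hence $(\mu,p\lambda)$ is blunt and
$\ell\ge8$, contrary to \eqref{eq short}.

So if the claim fails, then $y$ is not a point and, after a translation, the
extended core contains $\lambda,e,y\lambda$, where $\lambda$ is the last edge
of $\beta$. Let $C_0$ be the face, $C$ or an elbow, whose outer path contains
$e$, and let $r$ be its point.

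Suppose that this outer path also contains $\lambda$; the case of $y\lambda$
is symmetric. The face containing $y\lambda$ shares an edge $\mu$ with $C_0$.
Then $e,\mu,y\lambda$ is a triangle, whose corner $(e,y\lambda)$ has point
$y\cdot r$ and the same weight as $(\lambda,e)$. If $C_0$ has length $4$, the
triangle has two sharp corners. Otherwise $C_0=C$, and $(\mu,y\lambda)$ is a
corner of an elbow. The other two corners of the triangle are then blunt,
so $\lambda e\mu$ is a blunt path in $C$, and $\ell\ge12$. Both cases are
impossible.

Thus $C_0=C$ has outer path $e$, length $4$, and two adjacent elbows, with
which it shares edges $\mu$ and $\mu'$. The points of these elbows are
interchanged by $y$. So $e,\mu,y\mu'$ is a triangle with sharp corners at $r$
and $y\cdot r$. This contradiction proves the claim.

\step{Step 7. Conclusion.}
The extended core has length $\ell-i-s+2\alpha'$. Going round the other side
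of $C$ and of the elbows joins its ends by a path of length $i+s$. As $\ell$
is even, Step 6 gives
\[
i\ge\ell/2+\alpha'-s .
\]
By \eqref{eq charge}, $5-w+\alpha\le(6-2c-\ell/2)+2s+s'$. If $i\ge3$, then
$c\ge2$ for $\ell\le6$, and $c\ge1$ for $\ell=8,10$. So the charge is at most
$2s+s'$.

If $i\le2$, then $i=2$ and $\alpha'=0$, and either $\ell=8$ and $s=2$, or
$\ell=4$. It suffices to show that $\alpha=0$. Let $r$ be the point of $C$,
and suppose that $C$ shares an edge $\mu$ with an elbow.

If $\ell=8$, the core is a whole unit of length $4$. The elbow contains the
second and third edges of a neighboring unit, which lies in $Y_{v\cdot r}$ for
the element $v=v_j^{\pm1}$ of the pivot. Then $\mu$ and the first edge of that
unit have the two common points $r$ and $v\cdot r$, which is impossible.

If $\ell=4$, then $C$ meets the elbow at a pivot, and the element $v$ of the
pivot carries the outer path of $C$ to that of the elbow. So $\mu$ and
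$v^{-1}\mu$ form sharp corners at $r$ with the same outer edge of $C$. Hence
they are equal or form a sharp corner. This contradicts $(**)$ and Lemma
\ref{lem local}(3).
\end{proof}

\section{Factoring out a high power}

In this section $(G,K)$ satisfies (A1)--(A3), $P$ is a maximal elementary
subgroup, and (A4) holds for all pairs not contained in a conjugate of $P$.
We assume one of the following.
\begin{itemize}
\item[(i)] $P=\lan h\ran$, and every involution of $G$ is a point.
\item[(ii)] $P=\lan\nu,t\ran$ and $h=\nu t$, where $t$ is an involution with
$C_G(t)=\lan t\ran$, and every involution of $G$ is conjugate to $\nu$ or $t$.
\end{itemize}
We use the notation of Lemma \ref{lem dehn}, with $m$ large and odd.

\begin{prop}\label{prop fill}
For all large odd $m$ the pair $(G_m,K)$ is admissible.
\end{prop}

\begin{lemma}\label{lem torsion}
\begin{enumerate}
\item $(G_m,K)$ satisfies {\rm(A1)} and {\rm(A2)}, and its involutions are
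points.
\item A nontrivial element of $P_m$ that lies in a conjugate of $K$ is an
involution.
\item Let $u\in G$ have finite order and map to a nontrivial element of $K_p$,
for a point $p$ of $G_m$. Then $u\in K_x$ for an involution $x\in G$ that maps
to $p$. If the image of $u$ is in $U_p$, then $u\in U_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ be a Rips complex of $G$ in which every finite subgroup has a
contractible fixed set \cite{MS}. For each coset of $P$, attach equivariantly
the mapping cylinder of a $P$-map from a line to $E$. This does not change the
equivariant homotopy type, and we keep the name $E$. By Lemma
\ref{lem dehn}(2), $N_m\backslash E$ is homotopy equivalent to a wedge of
circles, represented by the images of the lines. Coning these off by discs
gives a contractible $G_m$-complex, in which $P_m$ acts on a disc in the usual
way.

Let $g\in G_m$ have prime order. The components of its fixed set in
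$N_m\backslash E$ correspond to the $N_m$-conjugacy classes of its lifts of
finite order in $G$. We apply Lemma \ref{lem smith}.

If $g$ rotates a disc, the center is an isolated fixed point, hence the only
one. So $g$ has finite centralizer and no lift of finite order. This proves
(2).

Otherwise $g$ fixes a diameter in each disc that it preserves. As $m$ is odd,
such a diameter joins the component of a point to the component of a conjugate
of $t$. A component of the second kind meets exactly one diameter, because $t$
lies in only one conjugate of $P$. By connectedness, $g$ has exactly one
$N_m$-class of lifts of finite order that are not conjugate to $t$. So
$C_{G_m}(g)$ is the image of the centralizer of such a lift. Also every
conjugation between elements of $K$ of prime order lifts to $G$. This proves
(1).

For (3), let $u_0$ be a power of $u$ of prime order. If $u_0$ is conjugate to
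$t$, then $u=u_0$, and we take $x=u$. Otherwise $u_0\in K_x$ for a point $x$
over $p$, by what was just shown, and $u\in C_G(u_0)\le K_x$. Finally $K_x$
embeds in $G_m$.
\end{proof}

Fix a nonprincipal ultrafilter on a set of large odd integers $m$. Let $\GG$
and $\PP$ be the ultraproducts of the $G_m$ and of the $P_m$. Then $G\le\GG$.
For a maximal elementary subgroup $D$ not conjugate to $P$, let $\DD\le\GG$ be
its ultrapower.

\begin{lemma}\label{lem amalgam}
The natural maps from $\PP*_PG$ and from $\PP*_PG*_D\DD$ to $\GG$ are injective.
\end{lemma}
\begin{proof}
We treat the second map; for the first, omit $D$. An element of $G\cap\PP$
conjugates $h$ to $h^{\pm1}$, so $G\cap\PP=P$. Similarly $G\cap\DD=D$. Suppose
that a reduced word $g_0b_1g_1\cdots b_kg_k$ is trivial in $\GG$, where $k\ge1$,
$g_i\in G$, and $b_i$ lies in $\PP\sm P$ or in $\DD\sm D$.

For almost all $m$ this gives a closed path in the cusped space. Represent
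$b_i$ by two vertical segments and a horizontal edge in a horoball $H_i$. The
distance between the ends of this part tends to infinity, since $b_i\notin G$.
The closed path has boundedly many geodesic sides. By Lemma \ref{lem dehn}(3),
each side lies in a bounded neighborhood of the others. Looking at a point of
large fixed depth on a vertical side, we see that each $H_i$ equals some $H_j$
with $j\ne i$.

Choose such $i<j$ with $j-i$ minimal. As the word is reduced, $j>i+1$. Close up
the path $g_ib_{i+1}\cdots g_{j-1}$ inside $H_i$. The horoball $H_{i+1}$ occurs
only once in this closed path, and the same argument gives a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop fill}]
Suppose that (A3) or (A4) fails for infinitely many $m$, and take the
ultrafilter on these $m$. In both cases there are distinct points $p,q$ of $G_m$
such that $K_p*K_q\to G_m$ is not injective. For (A3) these are $p_1,p_2$, and
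for (A4) they are the given pair. Apply Lemma \ref{lem pingpong} in the cusped
space of $(G_m,P_m)$, and conjugate.

If the point given by that lemma has depth greater than $c$, then $p,q\in P_m$
by Lemma \ref{lem torsion}(2). Otherwise $K_p$ and $K_q$ contain nontrivial
elements of bounded word length. In $\GG$ these are elements of $G$ of finite
order, so $p$ and $q$ are involutions of $G$ by Lemma \ref{lem torsion}(3). In
case (ii) all involutions of $\PP$ are conjugate, and $t=s\nu s^{-1}$ for some
$s\in\PP\sm P$. So in all cases the conjugates of $K$ that centralize $p$ and $q$
in $\GG$ lie in $\PP*_PG$.

\step{Condition {\rm(A3)}.}
The elements $u_1,u_2,u_1u_2$ of $\PP*_PG$ have finite order. By Serre's lemma
we may assume that they all lie in $\PP$ or all lie in $G$. In $\PP$ they would be
three involutions with product $1$, which is impossible as $m$ is odd. In $G$,
Lemma \ref{lem torsion}(3) and Remark \ref{rem A}(3) give $p=q$.

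\step{Condition {\rm(A4)}.}
Here $pq$ has infinite order in $G_m$. So $p,q\in G$, and they lie in a maximal
elementary subgroup $D$ not conjugate to $P$. In $\GG$ a cyclically reduced
relation has the form
\[
v_1d_1\cdots v_kd_k=1,\qquad 1\le k\le4,
\]
where $v_i$ is a bend at $p_i\in\{p,q\}$, the element $d_i$ lies in the
ultrapower of $\lan p,q\ran$, and $d_i\cdot p_{i+1}\ne p_i$, with indices modulo
$k$. If $p_i$ is a point of $G$, then $v_i\in G$. Otherwise $p_i=f_i\cdot t$, with
$f_i\in G$ depending only on $p_i$, and we write $v_i=f_isu_is^{-1}f_i^{-1}$ with
$u_i\in U\sm\lan\nu\ran$.

The relation is now a cyclic word in $\PP*_PG*_D\DD$. Its syllables outside $G$
are the $s^{\pm1}$ and those $d_i$ that are not in $D$. There is such a syllable,
by (A4) for $G$. By Lemma \ref{lem amalgam} we get a nonconstant closed path in
the Bass--Serre tree, and such a path backtracks at least twice. So at least twice
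the element of $G$ between two consecutive syllables from $\DD$, or from $\PP$,
lies in $D$, respectively in $P$.

For $\DD$ this is excluded by Remark \ref{rem A}(2). Also $u_i\notin P$. So at
least twice we have
\[
f_i^{-1}gf_j\in P,\qquad g=d_iv_{i+1}\cdots v_{j-1}d_{j-1},
\]
where all factors of $g$ lie in $G$. If $j=i+1$, then $p_i$ and $d_i\cdot p_j$ are
distinct involutions of $D\cap f_iPf_i^{-1}$, which is impossible. As $k\le4$, it
follows that $j=i+2$. Then $p_{i+1}$ is a point of $G$, so $p_i=p_j$ and
$f_i=f_j$. Hence $g$ and $p_i$ lie in the dihedral group $f_iPf_i^{-1}$, and one of
$g$, $gp_i$ has square $1$. But the square of an element of $U_p*U_q$ with exactly
one bend is nontrivial and has at most two bends. This contradicts (A4) for $G$.
\end{proof}

\section{The proof of Theorem \ref{thm main}}

\begin{lemma}\label{lem step}
Let $(G,K)$ be admissible and $g\in G$. There are an admissible pair $(G^*,K^*)$
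and an epimorphism $G\to G^*$ that embeds $K$ in $K^*$, preserves $a$, and maps $g$
to an element of finite order.
\end{lemma}
\begin{proof}
We may assume that $g$ has infinite order. Let $D$ be the maximal elementary
subgroup containing it. If $D$ is cyclic, apply Proposition \ref{prop fill}.
Otherwise, after a conjugation, $D=\lan\nu,\nu'\ran$. Apply Proposition
\ref{prop mid}, and then Proposition \ref{prop fill} to $(G',K')$ and
$P=\lan\nu,t\ran$. As $m$ is odd, $D$ maps onto the finite group $P_m$. So $G$ maps
onto the quotient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Let $F=\lan a\ran*\lan b\ran$, where $a$ has order $2^n$ and $b$ has infinite order.
The action on the Bass--Serre tree shows that $(F,\lan a\ran)$ is admissible. Apply
Proposition \ref{prop fill} to $\lan b\ran$ and then to $\lan ab\ran$, with exponents
prime to $6$. Then enumerate the elements of $F$ and apply Lemma \ref{lem step} to
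each in turn.

The direct limit $H$ is a periodic quotient of $F$, and its involutions are
conjugate. The union $L$ of the groups $K$ embeds in $H$, and $C_H(\nu)=L$. Since
$\nu$ is the only involution of $L$, every product $\nu\nu^g$ has odd order. Hence,
as in \cite[Lemma 3.4]{Se},
\begin{equation}\label{eq polar}
g\in L\,\lan\nu\nu^g\ran\qquad\text{for all }g\in H.
\end{equation}
So the quotient of $H$ by the normal closure of $\nu$ is an image of the
$\{2,3\}$-group $L$. It is generated by $b$ and $ab$, whose orders are prime to $6$,
so it is trivial.

Let $M$ be a maximal normal subgroup of $H$, and put $G=H/M$. Then $M$ contains no
involution. So $a$ has order $2^n$ in $G$, and the involutions of $G$ are conjugate.
By \eqref{eq polar}, $C_G(\nu)$ is the image of $L$. Now (1) and (2) follow from
Remark \ref{rem K}(2).

Finally, suppose that $G$ is finite. As $N_G(\lan a\ran)\le C_G(\nu)$, the cyclic group
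$\lan a\ran$ is a Sylow $2$-subgroup of $G$. By Burnside's theorem $G$ has a normal
$2$-complement, which contradicts its simplicity. Hence $G$ is infinite.
\end{proof}

\end{document}
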